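\documentclass{article}
\usepackage{fullpage,amsmath,amsthm,amssymb}
\newtheorem{theorem}{Theorem}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}{Definition}
\newcommand{\Oish}{\widetilde{O}}
\newcommand{\eps}{\varepsilon}
\newcommand{\gap}{\mathrm{gap}}
\newcommand{\val}{\mathrm{val}}
\newcommand{\dev}{\mathrm{dev}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Hc}{\mathcal{H}}

\title{Near-Tight Bounds for the Directed Flow-Cut Gap\\ with $k$ Demand Pairs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We show that the flow-cut gap for $n$-node directed graphs with $k\le n$ demand pairs is
$\Theta(k)\cdot 2^{-\Theta(\log^2 k/\log n)}$.
Thus the trivial bound $k$ is tight up to a constant factor exactly when $k\le 2^{O(\sqrt{\log n})}$, and up to a factor $k^{o(1)}$ exactly when $k\le n^{o(1)}$.
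It was previously known to be tight for $k=O(\log n/\log\log n)$, by Saks, Samorodnitsky, and Zosin (Combinatorica '04), and known to be improvable only for $k\ge n^{1/3+o(1)}$, by Bodwin and Samborska (2026).

For polynomially many demands, we prove an upper bound of $\Oish(k^{1-2/r}n^{2/(r(r+1))})$ for every fixed integer $r\ge2$.
The case $r=2$ is the Bodwin--Samborska bound with its $n^{o(1)}$ factor reduced to a polylogarithm.
All of our upper bounds come with approximation algorithms for directed multicut.
\end{abstract}

\section{Introduction}

For a single source and sink, the Min-Cut Max-Flow (MCMF) Theorem equates the largest flow with the cheapest cut.
For $k$ demand pairs, the largest multiflow still equals the cheapest fractional multicut, but the cheapest integral multicut can cost more.
The worst ratio between the two is the \emph{flow-cut gap}.
We write $\gap(n,k)$ for its supremum over directed graphs with at most $n$ nodes and at most $k$ demand pairs.

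In undirected graphs the gap is $\Theta(\log k)$ \cite{LR99,GVY96}.
In directed graphs there are two kinds of upper bound in terms of $n$ and $k$ (see Table \ref{tbl:prior}).
The first is trivial: cutting each pair separately gives $\gap(n,k)\le k$.
The second ignores $k$.
After a sequence of improvements \cite{CKR05,Gupta03,AAC07}, Bodwin and Samborska \cite{BS26} recently proved a bound of $n^{1/3+o(1)}$, to be compared with the $\widetilde\Omega(n^{1/7})$ lower bound of Chuzhoy and Khanna \cite{CK09}.

So for $k\le n^{1/3}$, to our knowledge, nothing has been known to beat cutting the pairs one at a time.
Saks, Samorodnitsky, and Zosin \cite{SSZ04} showed that the gap can approach $k$, but their graphs have size exponential in $k$.
Whether the trivial bound is tight has remained open throughout the range $\log n\le k\le n^{1/3}$.
Our main result answers this question.

\begin{table}[t]
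\centering
\renewcommand{\arraystretch}{1.35}
\begin{tabular}{ccc}
\textbf{Flow-Cut Gap} & \textbf{Notes} & \textbf{Citations}\\ \hline
$\le k$ & MCMF Theorem & \\
$O(n^{1/2})$ & & \cite{Gupta03} (see also \cite{CKR05})\\
$\Oish(n^{11/23})$ & & \cite{AAC07}\\
$\le n^{1/3+o(1)}$ & & \cite{BS26}\\
$\Oish(k^{1-2/r}n^{2/(r(r+1))})$ & any fixed $r\ge2$ & \textbf{this paper}\\
$O(k)\cdot2^{-\Omega(\log^2k/\log n)}$ & all $k\le n$ & \textbf{this paper}\\ \hline\hline
$\Omega(k)$ & $k=O(\log n/\log\log n)$ & \cite{SSZ04}\\
$\widetilde\Omega(n^{1/7})$ & $k$ polynomial in $n$ & \cite{CK09}\\
$\Omega(k)\cdot2^{-O(\log^2k/\log n)}$ & all $k\le n$ & \textbf{this paper}
\end{tabular}
\caption{\label{tbl:prior}Upper bounds (top) and lower bounds (bottom) for directed graphs with $n$ nodes and $k$ demand pairs.}
\end{table}

\begin{theorem}[Main Result]\label{thm:main}
There are constants $c_1,c_2>0$ such that, for all $3\le k\le n$,
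$$c_1k\cdot 2^{-c_2\log^2k/\log n}\ \le\ \gap(n,k)\ \le\ c_2k\cdot 2^{-c_1\log^2k/\log n}.$$
Costs may be placed either on edges or on vertices.
\end{theorem}

In particular, the smallest graphs with $k$ demand pairs and gap $\Omega(k)$ have $k^{\Theta(\log k)}$ nodes.
All upper bounds in this paper remain valid if $k$ counts only the distinct sources, so the condition $k\le n$ does not restrict them.

\subsection{Polynomially Many Demands}

When $k=n^{\Omega(1)}$ the constants in Theorem \ref{thm:main} become exponents, and we can say more about them.
Let $W$ be the sum of the weights in a minimum fractional multicut.
The notation $\Oish$ hides powers of $\log n$.

\begin{theorem}\label{thm:poly}
For every fixed integer $r\ge2$, the edge and vertex flow-cut gaps are at most
$$\Oish\left(k^{1-\frac2r}\,n^{\frac{2}{r(r+1)}}\right)
\qquad\text{and at most}\qquad
\Oish\left(\left(k^{(r-2)(r+1)}\,W^2\right)^{\frac1{(r-1)(r+2)}}\right).$$
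\end{theorem}

For $r=2$ these bounds are $\Oish(n^{1/3})$ and $\Oish(W^{1/2})$, which sharpen the two main theorems of \cite{BS26}.
The next two cases give $\Oish(k^{1/3}n^{1/6})$ and $\Oish(k^{1/2}n^{1/10})$.
The family improves polynomially on $\min\{k,n^{1/3}\}$ whenever $n^{\eps}\le k\le n^{1/2-\eps}$.
For example, at $k=n^{1/3}$ it gives $\Oish(n^{4/15})$.
As $\log n/\log k$ grows, the saving in the exponent of $k$ is optimal up to a factor that tends to two.

\begin{theorem}\label{thm:two}
For every fixed integer $C\ge7$,
$$\Omega\left(k^{1-\frac1{C-4}}\right)\ \le\ \gap(k^C,k)\ \le\ \Oish\left(k^{1-\frac1{2C-1}}\right).$$
\end{theorem}

We do not close this factor of two.
We also do not determine the exponent of the gap as a function of $n$ alone; for unrestricted $k$, our improvement over \cite{BS26} is only in the lower-order factor.

\subsection{Relationship to Nearby Problems}

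\paragraph{Multicut Approximation Algorithms.}
For constant $k$, the trivial $k$-approximation for directed multicut is optimal under the Unique Games Conjecture \cite{CM17,Lee17}.
Our upper bounds are proved by rounding the LP, so they limit how far such hardness can extend.

\begin{corollary}
Edge and vertex multicut in directed graphs can be approximated, in expected polynomial time, within each upper bound of Theorems \ref{thm:main} and \ref{thm:poly}.
The ratio is $o(k)$ when $k=2^{\omega(\sqrt{\log n})}$, and $k^{1-\Omega(1)}$ when $k=n^{\Omega(1)}$.
\end{corollary}

\paragraph{The Sparsest Cut Gap.}
In the sparsest cut problem one minimizes the cost of a cut divided by the number of demand pairs that it separates.
Its relaxation is dual to maximum concurrent flow.
Both sides of our results carry over (see Section \ref{sec:red}).

\begin{corollary}\label{cor:sparsest}
The lower bounds in Theorems \ref{thm:main} and \ref{thm:two} hold for the sparsest cut gap.
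The upper bounds in Theorems \ref{thm:main} and \ref{thm:two} hold for it with an extra factor of $O(\log k)$.
\end{corollary}

\paragraph{Unique-Path Systems.}
The polynomial lower bound of \cite{CK09} is built on graphs with many long unique paths; see \cite{BHT23} for a general account.
Such graphs are usually obtained from lattice points in convex position, following Behrend \cite{Behrend46} and Hesse \cite{Hesse03}.
We use the same geometry.
For Theorem \ref{thm:two} we also let paths in similar directions overlap, as Bodwin and Hoppenworth \cite{BH23} do for hopsets.
The difference is that we spend one demand on an entire direction, rather than on each path, which is what keeps $k$ close to the gap.

\subsection{Organization}

Section \ref{sec:upper} proves the upper bounds and Section \ref{sec:lower} proves the lower bounds.
They can be read independently.
Each states a main lemma, derives the theorems from it, and then works down to its proof.
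Both use a single version of the problem, which Section \ref{sec:red} relates to the usual edge and vertex versions.

\section{Proof of the Upper Bounds}\label{sec:upper}

\subsection{Setup, Notation, and the Main Lemma}\label{sec:setup}

Logarithms are in base two, and $(x)_+=\max\{x,0\}$.
An \emph{instance} consists of a directed graph $G=(V,E)$ on $n$ nodes, positive node costs $c$, and $k$ \emph{demands} $(S_i,T_i)$ with $S_i,T_i\subseteq V$.
An \emph{$i$-path} is a simple path from $S_i$ to $T_i$.
A set $X\subseteq V$ \emph{cuts} demand $i$ if it meets every $i$-path, and it is a \emph{cut} if it cuts every demand.
A \emph{fractional cut} is a function $w:V\to[0,1]$ that sums to at least $1$ along every $i$-path, for every $i$.
Endpoints count in both definitions.

Fix a fractional cut $w$ and let $W=w(V)$.
We may assume that some $i$-path exists, so $W\ge1$.
We scale costs so that $\langle c,w\rangle=1$, and we assume $2\le k\le n$, adding isolated nodes if needed.
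Given a target $g\in[1,k]$ and an error parameter $\delta\in(0,1/14]$, put
$$R=\frac kg,\qquad Q=\lceil\log R\rceil+1,\qquad h=\lceil\log n\rceil+1,\qquad W_g=\min\left\{W,\frac ng\right\},$$
$$A=\frac{\delta^3g}{100Q^2h^2},\qquad \rho=\frac{64Q^2R}{\delta^2},\qquad
e_r=\frac{(r-2)(r+1)}2,\qquad \Phi_r=r\log A-e_r\log\rho.$$
Note that $Q\le h$ and $W_g\ge1$.
Up to lower-order factors, $A$ is $g$ and $\rho$ is $R$.

\begin{lemma}[Main Lemma]\label{lem:main}
Suppose that for some integer $r\ge2$,
\begin{equation}\label{eq:cond}
(1-7\delta)\,\Phi_r>\log(Q^2W_g)+r.
\end{equation}
Then a cut of cost at most $4Qg$ can be found in expected polynomial time.
\end{lemma}

\begin{proof}[Proof of the upper bound in Theorem \ref{thm:main}, assuming Lemma \ref{lem:main}]
Let $u=\log^2k/\log n$, so that $u\le\log k$.
We may assume that $u$ exceeds a large constant, since otherwise the trivial bound suffices.
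Take $\delta=1/14$ and choose $g$ so that $R=2^{u/200}$.
Since $R$ is large, $\rho\le R^2$ and $4Q\le\sqrt R$.
Since $g\ge k^{0.99}$ and $Q\le h\le\log^2k$, we also have $A\ge\sqrt k$.

Let $r=\lfloor 50\log k/u\rfloor\ge 49\log k/u$.
Then $r\log R\le\frac14\log k$, and so
$$(1-7\delta)\Phi_r\ \ge\ \frac12\left(\frac{r\log k}2-r^2\log R\right)\ \ge\ \frac{r\log k}{16}+\frac{r\log k}{16}\ >\ 3\log n+r.$$
This implies \eqref{eq:cond}.
The resulting cut has cost at most $4Qg\le k\cdot2^{-u/400}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:poly} and the upper bound in Theorem \ref{thm:two}, assuming Lemma \ref{lem:main}]
Take $\delta=1/(14h)$.
Then $1/(1-7\delta)\le1+1/h$ and $\log W_g\le h$, while
$$\Phi_r\ge(r+e_r)\log g-e_r\log k-O_r(\log h).$$
So there is a constant $C_r$ such that \eqref{eq:cond} holds whenever $g^{r+e_r}\ge h^{C_r}k^{e_r}W_g$.
We have $r+e_r=(r-1)(r+2)/2$ and $r+e_r+1=r(r+1)/2$.
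Solving for $g$ with $W_g\le n/g$ gives the first bound, and solving with $W_g\le W$ gives the second.
If the solution exceeds $k$, we use the trivial bound instead.
For Theorem \ref{thm:two}, take $n=k^C$ and $r=2C-2$.
\end{proof}

\subsection{Intuition for the Proof of Lemma \ref{lem:main}}

Our algorithm is a variant of the one in \cite{BS26}, which in turn builds on \cite{Gupta03}.
From \cite{BS26} we take the random level cuts and the function $\val$, the epochs with a gradually relaxed weight cap, the idea of a path witness, and the two-hop shortcuts along one path.
We replace their charging scheme with an information-theoretic argument that runs over many scales.

Give demand $i$ a level function $f_i$, which rises from $0$ to $1$ along its paths.
After paying about $g$ for random level cuts, one arrives at roughly the following situation.
If $u$ can still reach $v$, then the total increase of all the $f_i$ from $u$ to $v$ is small.
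If the instance is still expensive to cut, then a typical node lies on paths of about $g$ different demands.

Consider a walk that repeatedly picks a path through its current node and follows it for a while.
A step of length $\sigma$ along an $i$-path raises $f_i$ by $\sigma$.
It may lower the other functions, but on average by only $k\sigma$ in total, since each has range $[0,1]$.
So a typical one of the $g$ functions present at the current node drops by at most $k\sigma/g=R\sigma$.

Now let the step lengths shrink by a factor somewhat larger than $R$ each time.
The gain made in one step then survives all later steps.
Few functions can show such a gain, so the end of the walk nearly identifies the demand used in each step.
There are about $\log g/\log R$ steps, and most of them reveal $\Omega(\log g)$ bits.
The end of the walk holds only $\log n$ bits, which forces $\log R=\Omega(\log^2g/\log n)$.

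To make this exact, we need a walk whose distribution does not drift.
We obtain one by taking the path witness from LP duality.

\subsection{Main Algorithm}

The algorithm maintains a set $X$ of cut nodes.
For each demand $i$ it also maintains nonnegative weights $x_i$ on $V\setminus X$ that sum to at least $1$ along every $i$-path of $G\setminus X$.
The \emph{mass} is $M=\sum_i\langle c,x_i\rangle$.

For $v\notin X$, let $f_i(v)$ be the smaller of $1$ and the least $x_i$-weight of a path in $G\setminus X$ from $S_i$ to $v$, endpoints included.
Then $f_i(v)\le f_i(u)+x_i(v)$ for each edge $(u,v)$.
A \emph{random level cut} for $i$ is the set $\{v: f_i(v)-x_i(v)<y\le f_i(v)\}$, where $y$ is uniform in $(0,1)$.
Define
$$\val(u,v)=\sum_{i=1}^k\big(f_i(v)-f_i(u)\big)_+.$$

\paragraph{Algorithm.}
\begin{enumerate}
\item Let $X=\{v:w(v)>1/g\}$, and let each $x_i$ be the restriction of $w$ to $V\setminus X$.
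\item While $M>g$, run the next \emph{epoch} $e=1,2,\dots$ as follows.
\begin{enumerate}
\item Compute the functions $f_i$, and let $\Lambda=2hM/g$. These stay fixed during the epoch.
\item For each $i$ independently, with probability $g/M$, take a random level cut for $i$. Let $X'$ be the union of these cuts. Accept $X'$ if $c(X')\le4g$ and $\val(u,v)\le\Lambda$ whenever $u$ reaches $v$ in $G\setminus(X\cup X')$. Otherwise discard it and try again.
\item Add the accepted set to $X$. Replace each $x_i$ by the cheapest valid weights for demand $i$ in $G\setminus X$, subject to $x_i\le(e+1)w$.
\end{enumerate}
\item For each $i$, add to $X$ a minimum-cost set that cuts demand $i$ in $G\setminus X$. Return $X$.
\end{enumerate}

The output is a cut because of step 3.
Step 2(c) is a feasible linear program that is separated by shortest paths, so it takes polynomial time.

\begin{lemma}\label{lem:trial}
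Each trial in step 2(b) is accepted with probability at least $1/2$.
\end{lemma}
\begin{proof}
A random level cut for $i$ contains $v$ with probability at most $x_i(v)$.
So $\E[c(X')]\le g$, and the cost test fails with probability at most $1/4$.

If $f_i(u)<y\le f_i(v)$, then on any path from $u$ to $v$, the first node with $f_i\ge y$ belongs to the level cut.
Hence $u$ still reaches $v$ with probability at most
$$\prod_i\left(1-\frac gM\big(f_i(v)-f_i(u)\big)_+\right)\le \exp\left(-\frac gM\val(u,v)\right).$$
When $\val(u,v)>\Lambda$ this is at most $\exp(-2h)\le1/(4n^2)$.
Take a union bound over the pairs.
\end{proof}

\begin{lemma}[Halving]\label{lem:halve}
Assume \eqref{eq:cond}. Then every epoch $e\le Q-1$ reduces the mass by a factor of at least two.
\end{lemma}

\begin{proof}[Proof of Lemma \ref{lem:main}, assuming Lemma \ref{lem:halve}]
The mass starts at most $k=Rg$, so the loop stops within $Q-1$ epochs.
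Step 1 costs at most $g$, and each epoch costs at most $4g$.
Step 3 costs at most $M\le g$, by the MCMF Theorem.
The total is at most $4Qg$.
\end{proof}

\subsection{Proof of Lemma \ref{lem:halve} and the Random Walk}

Suppose for contradiction that an epoch $e\le Q-1$ starts with mass $M>g$ and ends with mass $M'>M/2$.
For the rest of Section \ref{sec:upper}, the functions $f_i$ and the number $\Lambda$ are those of this epoch.
The set $X$ is taken at the end of the epoch, and $u\leadsto v$ means that $u$ reaches $v$ in $G\setminus X$.
Thus
\begin{equation}\label{eq:val}
u\leadsto v\quad\Longrightarrow\quad\val(u,v)\le\Lambda.
\end{equation}

A \emph{curve} is a map $\gamma:[0,1)\to V\setminus X$ such that each preimage $\gamma^{-1}(v)$ is an interval, and $\gamma(a)\leadsto\gamma(b)$ whenever $a\le b$.
We prove the next lemma in Section \ref{sec:witness}.

\begin{lemma}[Path Witness]\label{lem:witness}
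There is a finitely supported random pair $(\mathbf i,\gamma)$, consisting of a demand and a curve, with the following properties.
\begin{enumerate}
\item[(W1)] $f_{\mathbf i}(\gamma(b))-f_{\mathbf i}(\gamma(a))\ge(b-a)/Q-Q/g$ for all $a\le b$.
\item[(W2)] Each interval $\gamma^{-1}(v)$ has length at most $Q^2w(v)$.
\item[(W3)] For an independent uniform $a\in[0,1)$, and all $i$ and $v$, we have
$\Pr[\mathbf i=i,\ \gamma(a)=v]\le4Q\,c(v)w(v)/M$.
\end{enumerate}
\end{lemma}

Let $\mathcal D$ be the law of $(\mathbf i,\gamma,a)$, and let $\nu$ be the law of $\gamma(a)$.

Take the least $r\ge2$ that satisfies \eqref{eq:cond}, and put $s=r-1$.
We claim that $A\ge\rho^{s-1}$.
If $r=2$, this follows from $\Phi_2>0$.
Otherwise, minimality gives $0<\Phi_r-\Phi_{r-1}=\log A-s\log\rho$.
Since $A\le n$, the claim also shows that $s\le h$.
Define
$$\sigma_j=\delta\rho^{1-j}\quad(1\le j\le s),\qquad \sigma_{s+1}=0,\qquad \theta=\frac\delta A=\frac{100Q^2h^2}{\delta^2g}.$$
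By the claim, $\sigma_1\ge\dots\ge\sigma_s\ge\theta$.

\paragraph{The Walk.}
Draw $u_0$ from $\nu$. For $j=1,\dots,s$, do the following with fresh randomness.
\begin{itemize}
\item Draw $(i_j,\gamma_j,a_j)$ from $\mathcal D$ conditioned on $\gamma(a)=u_{j-1}$.
\item Draw $\ell_j$ uniformly from $[\sigma_j,2\sigma_j]$. Let $b_j=(a_j+\ell_j)\bmod1$ and $u_j=\gamma_j(b_j)$.
\end{itemize}
Finally, draw one more curve $\Gamma$ from $\mathcal D$ conditioned on $\gamma(a)=u_s$.

Rotation modulo $1$ preserves the uniform distribution.
So, by induction, $(i_j,\gamma_j,a_j)$ and $(i_j,\gamma_j,b_j)$ both have law $\mathcal D$, and every $u_j$ has law $\nu$.
Let $\Hc_j$ denote all random choices through step $j$, with $\Hc_0=u_0$.
We write $I$ for mutual information; see \cite{CT06} for the standard facts that we use.

\begin{lemma}[Decoding]\label{lem:decode}
For each $1\le j\le s$,
$$I(i_j;\Gamma\mid\Hc_{j-1})\ge(1-7\delta)\log(\sigma_j/\theta)-1.$$
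Moreover,
$$I(\ell_s;\Gamma\mid\Hc_{s-1},i_s,\gamma_s,a_s)\ge(1-7\delta)\log(\sigma_s/\theta)-1.$$
\end{lemma}

\begin{proof}[Proof of Lemma \ref{lem:halve}, assuming Lemmas \ref{lem:witness} and \ref{lem:decode}]
We have $\sigma_j/\theta=A/\rho^{j-1}$ and $\binom s2+(s-1)=e_r$.
So the chain rule and the $r$ inequalities of Lemma \ref{lem:decode} give
$$I(\Hc_s;\Gamma)\ge(1-7\delta)\Phi_r-r.$$
On the other hand, $\Gamma$ depends on $\Hc_s$ only through $u_s$, and $(u_s,\Gamma)$ has the law of $(\gamma(a),\gamma)$.
By (W2) and Jensen's inequality,
$$I(\Hc_s;\Gamma)\le I(\gamma(a);\gamma)\le\sum_{v:\nu(v)>0}\nu(v)\log\frac{Q^2w(v)}{\nu(v)}\le\log\big(Q^2w(V\setminus X)\big)\le\log(Q^2W_g).$$
The last step uses $w\le1/g$ outside $X$.
Together the two displays contradict \eqref{eq:cond}.
\end{proof}

\subsection{Proof of Lemma \ref{lem:decode}}

We use the following form of Fano's inequality.
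Suppose that an event determined by $(U,V',H)$ has probability at least $p$.
Suppose also that its probability is at most $p'\le1$ when $U$ is resampled from its law given $H$, independently of $V'$.
Then
\begin{equation}\label{eq:fano}
I(U;V'\mid H)\ge p\log(1/p')-1.
\end{equation}
Indeed, the left side is the relative entropy between the two joint laws, and passing to the indicator of the event cannot increase it.

Say that step $j$ \emph{wraps} if $a_j+\ell_j\ge1$.
This has probability at most $2\sigma_j$, so some step wraps with probability at most $4\delta$.
If step $j$ does not wrap, then $u_{j-1}\leadsto u_j$.

Call a node $v$ \emph{light} if $\nu(v)<\delta c(v)w(v)$.
Since $\langle c,w\rangle=1$, each $u_j$ is light with probability at most $\delta$.
If $v$ is in the support of $\nu$ and is not light, then (W3) gives
\begin{equation}\label{eq:spread}
\Pr[\mathbf i=i\mid\gamma(a)=v]\le\beta:=\frac{4Q}{\delta M}\qquad\text{for every }i.
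\end{equation}
We record that
\begin{equation}\label{eq:params}
\beta\Lambda=\frac{8Qh}{\delta g},\qquad \beta k\le\frac{4QR}\delta,\qquad \frac Qg\le\frac{0.01\,\theta}Q.
\end{equation}

Arrange the nodes of $\Gamma$, in the order visited, in a balanced binary search tree.
The \emph{hubs} $H(v)$ of a node $v$ on $\Gamma$ are its ancestors, including itself.
There are at most $h$ of them, and any two nodes have a common hub weakly between them.
For $v$ on $\Gamma$, let
$$\dev_i(v)=\sum_{m\in H(v):\ m\leadsto v}\big(f_i(v)-f_i(m)\big)_+\ +\sum_{m\in H(v):\ v\leadsto m}\big(f_i(m)-f_i(v)\big)_+.$$
By \eqref{eq:val}, we have $\sum_i\dev_i(v)\le2h\Lambda$.
The \emph{noise} after step $j$ is
$$N_j(i)=\big(f_i(u_j)-f_i(u_s)\big)_++\dev_i(u_s).$$

\begin{lemma}[Noise Bound]\label{lem:noise}
For each $j$, with probability at least $1-2\delta$,
$$N_j(i_j)\le\frac{0.24\,\theta+0.25\,\rho\sigma_{j+1}}Q.$$
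\end{lemma}
\begin{proof}
The nodes $u_{l-1}$ and $u_l$ have the same law.
So the expected total decrease of the functions in step $l$ equals their expected total increase:
$$\E\sum_i\big(f_i(u_{l-1})-f_i(u_l)\big)_+=\E\,\val(u_{l-1},u_l)\le\Lambda+2\sigma_lk.$$
Here we used \eqref{eq:val} when the step does not wrap, and $\val\le k$ when it does.
Summing over $l>j$ and using $s\le h$, we get
$\E\sum_iN_j(i)\le3h\Lambda+4k\sigma_{j+1}$.

Given $u_j$, the demand $i_j$ is independent of the later steps and of $\Gamma$, and hence of the function $N_j$.
Since $(i_j,\gamma_j,b_j)$ has law $\mathcal D$, the conditional law of $i_j$ obeys \eqref{eq:spread} unless $u_j$ is light.
By \eqref{eq:params},
$$\E\big[N_j(i_j)\cdot\mathbf 1\{u_j\text{ not light}\}\big]\le\beta(3h\Lambda+4k\sigma_{j+1})\le\delta\cdot\frac{0.24\,\theta+0.25\,\rho\sigma_{j+1}}Q.$$
Now apply Markov's inequality.
\end{proof}

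\begin{proof}[Proof of Lemma \ref{lem:decode}]
\emph{The demand $i_j$.}
We define a list $\mathcal L$ of demands from $u_{j-1}$ and $\Gamma$ alone.
Let $x$ be the first node of $\Gamma$ with $u_{j-1}\leadsto x$; the list is empty if there is none.
Put $i$ in $\mathcal L$ if some $m\in H(x)$ satisfies
$$u_{j-1}\leadsto m\qquad\text{and}\qquad f_i(m)-f_i(u_{j-1})\ge\frac{\sigma_j}{2Q}.$$
By \eqref{eq:val}, we have $|\mathcal L|\le2Qh\Lambda/\sigma_j$.

Suppose that no step wraps and that the bound of Lemma \ref{lem:noise} holds, so $N_j(i_j)\le0.49\,\sigma_j/Q$.
Then $u_{j-1}\leadsto u_s$, so $x$ exists and is no later than $u_s$ on $\Gamma$.
Let $m$ be a common hub of $x$ and $u_s$ that lies between them.
Then $u_{j-1}\leadsto m\leadsto u_s$, and by (W1) and \eqref{eq:params},
$$f_{i_j}(m)-f_{i_j}(u_{j-1})\ \ge\ f_{i_j}(u_j)-f_{i_j}(u_{j-1})-N_j(i_j)\ \ge\ \frac{(0.99-0.49)\,\sigma_j}Q.$$
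So $i_j\in\mathcal L$.

It follows that the event ``$u_{j-1}$ is not light and $i_j\in\mathcal L$'' has probability at least $1-7\delta$.
If $i_j$ is resampled given $\Hc_{j-1}$, then by \eqref{eq:spread} and \eqref{eq:params} the event has probability at most
$\beta\cdot2Qh\Lambda/\sigma_j\le\theta/\sigma_j$.
The first claim follows from \eqref{eq:fano}.

\emph{The length $\ell_s$.}
Fix $i_s,\gamma_s,a_s$, and $\Gamma$.
Call a length $\ell\ge0$ \emph{plausible} if $a_s+\ell<1$, the node $v=\gamma_s(a_s+\ell)$ lies on $\Gamma$, and $\dev_{i_s}(v)\le0.24\,\theta/Q$.
By Lemma \ref{lem:noise} with $j=s$, the true length is plausible with probability at least $1-4\delta$.

Let $\ell<\ell'$ be plausible, with nodes $v\leadsto v'$, and let $m$ be a common hub between $v$ and $v'$ on $\Gamma$.
Then $v\leadsto m\leadsto v'$.
This is clear if $v$ comes no later than $v'$ on $\Gamma$, and otherwise all three nodes reach each other.
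By (W1),
$$\frac{\ell'-\ell-0.01\,\theta}Q\le f_{i_s}(v')-f_{i_s}(v)\le\dev_{i_s}(v)+\dev_{i_s}(v')\le\frac{0.48\,\theta}Q.$$
So the plausible lengths lie in an interval of length at most $\theta$, and a resampled length is plausible with probability at most $\theta/\sigma_s$.
Apply \eqref{eq:fano} again.
\end{proof}

\subsection{Proof of Lemma \ref{lem:witness}}\label{sec:witness}

\paragraph{The Construction.}
Let $M'_i$ be the value of the linear program for demand $i$ in step 2(c), so that $\sum_iM'_i=M'$.
By duality there is a flow $\phi_i$ on the $i$-paths of $G\setminus X$ such that
$$M'_i=|\phi_i|-(e+1)P_i,\qquad\text{where } P_i=\sum_vw(v)\big(\phi_i(v)-c(v)\big)_+.$$
Here $|\phi_i|$ is the value of the flow and $\phi_i(v)$ is the amount that passes through $v$, which may exceed $c(v)$.

Let $\pi$ be a path in the support of $\phi_i$.
Follow the running maximum of $f_i$ along $\pi$, starting from $0$, and let $\Delta_\pi(v)$ be its increase at $v$.
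The function $f_i$ was defined from weights $x_i\le ew$, and it equals $1$ on $T_i\setminus X$.
Hence $\Delta_\pi(v)\le ew(v)$ and $\sum_v\Delta_\pi(v)=1$.
We discount overloaded nodes by setting
$$\omega_\pi(v)=\Delta_\pi(v)\cdot\min\{1,c(v)/\phi_i(v)\},\qquad|\omega_\pi|=\sum_{v\in\pi}\omega_\pi(v).$$
Summing the discount node by node gives $\sum_\pi\phi_i(\pi)(1-|\omega_\pi|)\le eP_i$.
Therefore
\begin{equation}\label{eq:keep}
\sum_\pi\phi_i(\pi)\left(|\omega_\pi|-\frac1{e+1}\right)\ \ge\ \frac e{e+1}|\phi_i|-eP_i\ =\ \frac e{e+1}M'_i\ \ge\ \frac{M'_i}2.
\end{equation}

Keep only the pairs $(i,\pi)$ with $|\omega_\pi|\ge1/Q$.
Since $e+1\le Q$, the others contribute negatively to \eqref{eq:keep}.
So the sum $Z$ of $\phi_i(\pi)|\omega_\pi|$ over the kept pairs is at least $M'/2\ge M/4$.
Choose a kept pair with probability $\phi_i(\pi)|\omega_\pi|/Z$, and let $\mathbf i=i$.
Let $\gamma$ visit the nodes of $\pi$ in order, spending a half-open interval of length $\omega_\pi(v)/|\omega_\pi|$ at $v$.

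\paragraph{Correctness.}
Property (W2) holds because $\omega_\pi(v)\le Qw(v)$ and $|\omega_\pi|\ge1/Q$.
For (W3), the probability in question is at most
$$\frac1Z\sum_{\pi\ni v}\phi_i(\pi)\,\omega_\pi(v)\le\frac{e\,w(v)c(v)}Z\le\frac{4Q\,c(v)w(v)}M.$$
For (W1), every node visited by $\gamma$ has $\Delta_\pi>0$, so $f_i$ equals its running maximum there.
Thus $f_i(\gamma(b))-f_i(\gamma(a))$ is the sum of $\Delta_\pi$ over the nodes after $\gamma(a)$, up to and including $\gamma(b)$.
This sum is at least $(b-a)|\omega_\pi|-\omega_\pi(\gamma(a))\ge(b-a)/Q-Q/g$. \qed

\section{Proof of the Lower Bounds}\label{sec:lower}

\subsection{Setup and the Main Lemma}

We build instances in the sense of Section \ref{sec:setup}.
The nodes form vertical columns over a base space $Y$, and demand $i$ corresponds to a hyperplane $z=\psi_i(x)$.
Any set that cuts demand $i$ will have to contain a surface close to that hyperplane.
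Convexity will force the surface to have nearly the slope of the hyperplane at most points.
The surfaces for different demands then rarely coincide, so a cut pays for each demand separately.
The following definition lists what we need.

\begin{definition}[Direction System]
Let $B\ge1$ and $\eps,T>0$, with $\eps T\ge100$.
A \emph{direction system} consists of a set $Y$, a finitely supported probability measure $\mu$ on $Y$, functions $\psi_1,\dots,\psi_k:Y\to\Z$, and bijections $\tau_1,\dots,\tau_k$ of $Y$ whose orbits are all infinite.
Writing
$$D(x,y)=\max_i\big(\psi_i(y)-\psi_i(x)\big),$$
we require the following for every $i$.
\begin{enumerate}
\item[(D1)] $D(x,\tau_ix)=\psi_i(\tau_ix)-\psi_i(x)$ for all $x$.
\item[(D2)] There are positive integers $m_{ij}$, for $j\ne i$, with $\sum_{j\neq i}m_{ij}\le T$, such that for all $x$ and all $\ell\ge m_{ij}$, the points $x^-=\tau_j^{-\ell}x$ and $x^+=\tau_i^\ell x$ satisfy
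$$D(x^-,x^+)\le\big(\psi_j(x)-\psi_j(x^-)\big)+\big(\psi_i(x^+)-\psi_i(x)\big)-\eps\ell.$$
\item[(D3)] $\sum_x\big(\mu(x)-\mu(\tau_ix)\big)_+\le1/T$.
\item[(D4)] $\E_{x\sim\mu}|\psi_i(x)|\le B\eps T$.
\end{enumerate}
\end{definition}

The function $D$ may be negative, but it satisfies the triangle inequality and $D(x,x)=0$.
Condition (D1) says that the orbits of $\tau_i$ are shortest paths, and (D2) says that a change of direction can be shortcut.

\begin{lemma}\label{lem:lower}
A direction system yields an instance with $k$ demands, $O(B\eps T\cdot|\mathrm{supp}\,\mu|)$ nodes, and a fractional cut of cost $O(B)$, in which cutting any set $J$ of demands costs at least $|J|/6$.
In particular, its gap is $\Omega(k/B)$.
\end{lemma}

\subsection{Lattice Constructions}

Fix positive integers $p_1,\dots,p_d$.
Let $Y=\Z\times\Z^d$, and index the demands by vectors $\alpha$ in a set $\mathcal A\subseteq\{0,\dots,q-1\}^d$.
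Define
$$\psi_\alpha(t,y)=\sum_{a=1}^dp_a\left(2\alpha_ay_a-\alpha_a^2\lfloor t/p_a\rfloor\right).$$
The map $\tau_\alpha$ increases $t$ by one, and adds $\alpha_a$ to $y_a$ for each $a$ such that $p_a$ divides the new value of $t$.
A step of $\tau_\alpha$ from time $t$ changes $\psi_\zeta$ by
$$\sum_{a:\ p_a\mid t+1}p_a\left(\alpha_a^2-(\alpha_a-\zeta_a)^2\right).$$
This is largest for $\zeta=\alpha$, so (D1) holds.

If $p_a\le\ell$, then coordinate $a$ is updated at least $\ell/(2p_a)$ times in any $\ell$ consecutive steps.
Take $\ell$ steps of $\tau_{\alpha'}$ followed by $\ell$ steps of $\tau_\alpha$.
Compare the total change of any $\psi_\zeta$ with the change of $\psi_{\alpha'}$ on the first part plus that of $\psi_\alpha$ on the second.
It is smaller by at least
\begin{equation}\label{eq:corner}
\frac\ell2\sum_{a:\,p_a\le\ell}\left((\alpha'_a-\zeta_a)^2+(\alpha_a-\zeta_a)^2\right)\ \ge\ \frac\ell2\cdot\#\{a:p_a\le\ell,\ \alpha_a\ne\alpha'_a\}.
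\end{equation}

\begin{proof}[Proof of the lower bound in Theorem \ref{thm:main}, assuming Lemma \ref{lem:lower}]
Let $16\le q\le k$, let $d=\lceil2\log k/\log q\rceil$, and let every $p_a$ be $1$.
A Hamming ball of radius $d/4$ has at most $2^dq^{d/4}\le q^{d/2}$ points.
Since $q^{d/2}\ge k$, we can greedily choose a set $\mathcal A$ of $k$ vectors at pairwise Hamming distance at least $d/4$.
By \eqref{eq:corner}, condition (D2) holds with $\eps=d/8$, $m_{ij}=1$, and $T=800k$.

Let $N=\lceil4Tq\sqrt d\,\rceil$.
Under $\mu$, let the coordinates be independent, with $t$ uniform on $\{0,\dots,2T-1\}$ and with $\Pr[y_a=y]$ proportional to $(N-|y|)_+^2$.
(This tapered distribution avoids losing a power of $d$.)
The normalizing constant is $(2N^3+N)/3$.
So a unit shift moves the vector of square roots of these probabilities by at most $\sqrt3/N$ in Euclidean norm.
The square of this (Hellinger) distance is subadditive over products, and the distance bounds total variation.
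Hence shifting $y$ by $\alpha$ changes its law by at most $q\sqrt{3d}/N\le1/(2T)$ in total variation.
The last layer $t=2T-1$ has mass $1/(2T)$, and (D3) follows.

The $y_a$ are independent and centered, so
$\E|\psi_\alpha|\le2q\sqrt d\,N+2Tdq^2\le12\,Tdq^2$.
Thus (D4) holds with $B=96q^2$.

Lemma \ref{lem:lower} now gives gap $\Omega(k/q^2)$ on $k^{O(d)}$ nodes.
Even after the conversion in Section \ref{sec:red}, the number of nodes is at most $2^{C_0\log^2k/\log q}$ for an absolute constant $C_0$.
Given $n$, choose
$$\log q=\max\left\{4,\ \lceil C_0\log^2k/\log n\rceil\right\}.$$
If $q\le k$, the instance has at most $n$ nodes.
If $q>k$, then $\gap(n,k)\ge1\ge k/q^2$ anyway.
\end{proof}

\begin{proof}[Proof of the lower bound in Theorem \ref{thm:two}, assuming Lemma \ref{lem:lower}]
Let $d=2C-8\ge6$.
At the loss of a factor depending only on $d$, assume that $k=q^d$ for an integer $q$.
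Let $\mathcal A=\{0,\dots,q-1\}^d$ and $p_a=q^{a-1}$.
If $\alpha$ and $\alpha'$ first differ in coordinate $a$, let $m_{\alpha\alpha'}=p_a$.
For given $\alpha$ and $a$ there are at most $q^{d-a+1}$ such $\alpha'$, so $\sum_{\alpha'}m_{\alpha\alpha'}\le dk$.
By \eqref{eq:corner}, condition (D2) holds with $\eps=1/2$ and $T=200dk$.

Let $\mu$ be uniform on the box $0\le t<2T$, $0\le y_a<2Tdq/p_a$.
A step from a random point leaves the box through the last layer with probability $1/(2T)$.
It leaves through coordinate $a$ with probability at most $\frac1{p_a}\cdot\frac{qp_a}{2Tdq}=\frac1{2Td}$.
This proves (D3).
On the box we have $|\psi_\alpha|\le6Td^2q^2$, so (D4) holds with $B=12d^2q^2$.

The gap is $\Omega_d(k/q^2)=\Omega_d(k^{1-1/(C-4)})$.
The number of nodes is
$$O_d\left(q^2T\cdot T\prod_{a=1}^d\frac{Tq}{p_a}\right)=O_d\left(q^{(d^2+7d+4)/2}\right)=O_d\left(k^{C-\frac12+\frac2d}\right)=o(k^C).\qedhere$$
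\end{proof}

\subsection{Proof of Lemma \ref{lem:lower}}

\paragraph{The Construction.}
Let $L=\lfloor\eps T/100\rfloor\ge1$ and $Z=\lceil10B\eps T\rceil+L$.
The nodes are the pairs $(x,z)$ with $x\in\mathrm{supp}\,\mu$ and $z\in\{-Z,\dots,Z\}$.
The node $(x,z)$ has cost $\mu(x)$.
There is an edge from $(x,z)$ to a different node $(y,z')$ whenever
$$z'\ge z+D(x,y)-1.$$
Let $F_i(x,z)=\psi_i(x)-z$, and set $S_i=\{F_i\le0\}$ and $T_i=\{F_i\ge L\}$.

Along any edge, $F_i$ increases by at most $1$.
So every $i$-path has at least $L+1$ nodes, and the constant weight $1/(L+1)$ is a fractional cut.
Its cost is $(2Z+1)/(L+1)=O(B)$.

\paragraph{Cuts Contain Surfaces.}
Let $X$ cut every demand in $J$, and fix $i\in J$.
Let $U_i$ be the set of nodes reachable from $S_i\setminus X$ in $G\setminus X$.
For every $y\in Y$, including those outside the support of $\mu$, define
$$h_i(y)=\min\Big\{\psi_i(y),\ \min_{(x,z)\in U_i}\big(z+D(x,y)\big)\Big\},\qquad o_i(y)=\psi_i(y)-h_i(y).$$
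By the definition of $D$ and the triangle inequality,
\begin{equation}\label{eq:lip}
h_i(y')\le h_i(y)+D(y,y')\qquad\text{for all }y,y'.
\end{equation}
Each $(x,z)\in U_i$ has $F_i(x,z)\le L-1$, and hence $z+D(x,y)\ge\psi_i(y)-L+1$.
So $0\le o_i\le L-1$.

Suppose that $y\in\mathrm{supp}\,\mu$ and $|\psi_i(y)|\le10B\eps T$.
We claim that
\begin{equation}\label{eq:surface}
(y,h_i(y))\in X\qquad\text{or}\qquad(y,h_i(y)-1)\in X.
\end{equation}
Both pairs are nodes, by the choice of $Z$.
The first lies in $S_i$, lies in $U_i$, or has an edge from $U_i$.
So if it is not in $X$, then it is in $U_i$.
In that case the second node, which is an out-neighbor of the first, lies in $U_i\cup X$.
It cannot lie in $U_i$, by the definition of $h_i(y)$.

\paragraph{Surfaces Have the Right Slope.}
On each orbit of $\tau_i$, the measure $\mu$ falls from its maximum to zero.
So by (D3), the maxima of $\mu$ on the orbits sum to at most $1/T$.
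Therefore
\begin{equation}\label{eq:orbit}
\text{a set with at most $b$ points on each orbit of $\tau_i$ has measure at most $b/T$.}
\end{equation}

By (D1) and \eqref{eq:lip}, the function $o_i$ is nondecreasing along each orbit of $\tau_i$.
Call $x$ \emph{$i$-steady} if
$$|o_i(\tau_i^\ell x)-o_i(x)|\le\eps|\ell|/3\qquad\text{for all }\ell\in\Z.$$
We bound the number of unsteady points by the covering argument from the Hardy--Littlewood maximal inequality.
Identify an orbit with $\Z$, and take any finite set of points that fail for some $\ell>0$.
Repeatedly take the leftmost uncovered point $x$, with its $\ell$, and cover $[x,x+\ell)$.
These intervals are disjoint, and $o_i$ grows by more than $\eps\ell/3$ from $x$ to $x+\ell$.
So their total length is at most $3L/\eps$.
Failures with $\ell<0$ are symmetric.
Each orbit therefore has at most $6L/\eps\le0.06\,T$ points that are not $i$-steady.

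Call $i$ \emph{good at $x$} if $x$ is $i$-steady and $|\psi_i(x)|\le10B\eps T$.
By \eqref{eq:orbit}, (D4), and Markov's inequality, each $i\in J$ is good with probability at least $0.84$ over $x\sim\mu$.

\paragraph{Surfaces Rarely Meet.}
For distinct $i,j\in J$, call $x$ an \emph{$(i,j)$-collision} if both demands are good at $x$ and $h_i(x)=h_j(x)$.
Let $x$ be a collision, let $\ell\ge m_{ij}$, and take $x^-,x^+$ as in (D2).
Steadiness gives
$$\psi_j(x)-\psi_j(x^-)\le h_j(x)-h_j(x^-)+\frac{\eps\ell}3,\qquad
\psi_i(x^+)-\psi_i(x)\le h_i(x^+)-h_i(x)+\frac{\eps\ell}3.$$
Combining these with \eqref{eq:lip} and (D2), we get
$$h_j(x^+)\le h_j(x^-)+D(x^-,x^+)\le h_i(x^+)-\frac{\eps\ell}3.$$
So $x^+$ is not a collision.
Each orbit of $\tau_i$ thus has at most $m_{ij}$ collisions, and by \eqref{eq:orbit} the $(i,j)$-collisions have measure at most $m_{ij}/T$.

\paragraph{Bound on Cost.}
We finish with a second-moment estimate, as in C\'ordoba's bound for Kakeya sets \cite{Cordoba77}.
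Let $N(x)$ be the number of demands in $J$ that are good at $x$.
Let $K(x)$ be the number of distinct values $h_i(x)$ among them.
Let $P(x)$ be the number of ordered pairs $(i,j)$ of them with $h_i(x)=h_j(x)$, including the pairs with $i=j$.
We have shown that
$$\E N\ge0.84\,|J|\qquad\text{and}\qquad\E P\le|J|+\sum_{i\in J}\sum_{j\ne i}\frac{m_{ij}}T\le2|J|.$$
By Cauchy--Schwarz, $N\le\sqrt{KP}$ at each point, and so $(\E N)^2\le\E K\cdot\E P$.
Hence $\E K\ge|J|/3$.
By \eqref{eq:surface}, the column over $x$ contains at least $K(x)/2$ nodes of $X$.
Therefore $c(X)\ge\E K/2\ge|J|/6$. \qed

\section{Reductions Among Cut Problems}\label{sec:red}

It remains to connect the instances of Section \ref{sec:setup} to the usual problems.
In the edge problem, a cut must contain an edge of every path joining a demand pair.
In the vertex problem, it must contain an internal vertex of every such path.
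The reductions are known, and we include them to check that they preserve $k$.
Elements of cost zero can be cut in advance, and fractional weights can be truncated at $1$.

\paragraph{From Vertex Cuts.}
Create one demand for each source $s$.
Let $S_i$ be the out-neighbors of $s$, and let $T_i$ be the in-neighbors of the sinks paired with $s$.
The interior of a simple path from $s$ to one of these sinks is an $i$-path, and every $i$-path contains such an interior.
So the integral and fractional cuts are unchanged.

\paragraph{From Edge Cuts.}
We use a one-sided form of the reduction in \cite{BS26}.
Give an edge the label $0$ if its weight is at most $1/(2n)$.
Otherwise its label is its weight, rounded up to a power of two.
For each vertex $v$ and label $\lambda$, represent the edges that enter $v$ with label $\lambda$, if there are any, by a single node $(v,\lambda)$.
This node has their total cost, and it has weight $\min\{1,2\lambda\}$.
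For each edge $(u,v)$ with label $\lambda$, add an edge from every node $(u,\lambda')$ to $(v,\lambda)$.
For each source $s$, let $S_i$ be the nodes that represent an edge leaving $s$, and let $T_i$ be the nodes $(t,\lambda)$ with $t$ a sink paired with $s$.

Every $i$-path has the same label sequence as some walk joining a demand pair.
That walk contains a simple path, on which the edges of label $0$ have total weight at most $1/2$.
So the new weights form a fractional cut.
Conversely, each simple path joining a demand pair maps to an $i$-path, so a cut in the new instance gives an edge cut of the same cost.
There are $O(n\log n)$ nodes, and the fractional cost and total weight grow by a factor of at most $4$.
This affects only the constants and logarithmic factors in our upper bounds.

\paragraph{To Edge and Vertex Cuts.}
For the lower bounds, add a source $s_i$ with edges to $S_i$ and a sink $t_i$ with edges from $T_i$.
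This gives a vertex instance with $k$ demand pairs.
For an edge instance, also split each original node into an edge that carries its cost, and give all other edges a prohibitive cost.
The result has at most $2n+2k$ nodes and the same gap.

\begin{proof}[Proof of Corollary \ref{cor:sparsest}]
The relaxation minimizes $\langle c,w\rangle/\sum_id_i$, where $d_i$ is the $w$-distance between the $i$th pair.
In the instances of Lemma \ref{lem:lower} this is $O(B/k)$, while every integral cut has sparsity at least $1/6$.
This proves the lower bounds.

For the upper bounds we use the standard reduction to multicut (see, e.g., \cite{AAC07}).
Scale and reorder so that $d_1\ge\dots\ge d_k$ and $\sum_id_i=1$.
Some $j$ has $jd_j\ge1/(1+\ln k)$.
Then $w/d_j$ is a fractional multicut for the first $j$ pairs.
Rounding it gives a cut of sparsity at most $\gap(n,k)\cdot\langle c,w\rangle/(jd_j)$.
\end{proof}

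\end{document}
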